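\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\E}{\mathop{\mathbb{E}}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\title{The determinant equation in four primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hardy--Littlewood formula for the number of solutions of
$p_1p_2-p_3p_4=h$ in primes $N<p_i\le 2N$, for almost all $h$ in any
interval of length $(\log N)^B$. We also obtain results of Goldbach type
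for products of two primes of equal size in intervals of the same length.
\end{abstract}

\section{Introduction}

A prime matrix is a square matrix all of whose entries are primes. Nevo and
Sarnak~\cite{NS} proved that, for $n\ge3$, the $n\times n$ prime matrices of
a given non-zero determinant are Zariski dense in the corresponding
hypersurface, unless there is an obstruction at the prime $2$. The case
$n=2$ is open. Its quantitative form concerns
\[
r(h):=\sum_{\substack{N<p_1,p_2,p_3,p_4\le 2N\\ p_1p_2-p_3p_4=h}}
\log p_1\log p_2\log p_3\log p_4 .
\]
For $h\ne0$ the circle method predicts that $r(h)$ is close to
$\mathfrak S(h)\mathfrak I(h/N^2)N^2$, where
\[
\mathfrak S(h):=\sum_{q\ge1}\frac{\mu^2(q)c_q(h)}{\varphi(q)^2},\qquad
\mathfrak I(v):=\int_\R\rho(u)\rho(u+v)\,du .
\]
Here $c_q$ is the Ramanujan sum, and $\rho(u):=\min(\log u,\log(4/u))$ on
$[1,4]$, with $\rho=0$ elsewhere. Thus $\mathfrak S$ is the twin prime
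singular series, and $\mathfrak S(h)\ge1$ for even $h$.

When two entries of the matrix carry smooth weights, the other two may carry
arbitrary ones. This was shown by Duke, Friedlander and
Iwaniec~\cite{DFI95} using their bound for Kloosterman
fractions~\cite{DFI97}, which has since been sharpened in
\cite{BC,DRZ,Pas}. With four primes there is no smooth variable, and the
problem is a binary one. It is then natural to average over $h$ and to ask
how short the average can be.

For pairs of primes of size $X$, intervals of length $X^{1/3+\eps}$ were
reached by Mikawa~\cite{Mik} and by Perelli and Pintz~\cite{PP}, and
intervals of length $X^{8/33+\eps}$ by Matom\"aki, Radziwi\l\l{} and
Tao~\cite{MRT}. For products of two primes, Evans~\cite{Ev} reached
$(\log X)^{19+\eps}$, provided one of the two primes is only a power of
$\log X$. As in the work of Matom\"aki and Radziwi\l\l~\cite{MR}, the saving
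comes from this small factor. Such a factor is absent from $r(h)$, and we
know of no published result for $r(h)$ in intervals of length $N^\eps$. We
show that a power of $\log N$ is nevertheless enough.

\begin{theorem}\label{t1}
For every $A>0$ there is $B>0$ with the following property. If $\mathcal H$
is any set of $H\ge(\log N)^B$ consecutive integers, then
\[
r(h)=\mathfrak S(h)\,\mathfrak I(h/N^2)\,N^2+O_A\big(N^2(\log N)^{-A}\big)
\]
for all but $O_A(H(\log N)^{-A})$ of the $h\in\mathcal H$.
\end{theorem}

\begin{remark}
The theorem solves the averaged problem. It does not give infinitely many
prime matrices for any fixed determinant. Our value of $B$ is very large,
and the implied constants are ineffective because Siegel's theorem is used.
\end{remark}

The first corollary says that almost every even integer is the determinant
of a prime matrix whose entries are exponentially larger than itself. The
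second is the counterpart of Theorem~\ref{t1} for sums.

\begin{corol}\label{c1}
There is $\delta>0$ such that all but $O(H^{1-\delta})$ even integers
$0<h\le H$ are determinants of $2\times2$ prime matrices with all entries
between $\exp(H^\delta)$ and $2\exp(H^\delta)$.
\end{corol}

\begin{corol}\label{c2}
For every $A>0$ there is $B>0$ such that, if $(\log x)^B\le H\le x$, then
all but $O_A(H(\log x)^{-A})$ even integers in $[x,x+H]$ can be written in
each of the forms
\[
p_1p_2+p_3p_4\qquad\text{and}\qquad p+p_1p_2,
\]
where $p$ is prime and the $p_i$ are primes in $(\sqrt{x/3},2\sqrt{x/3}]$.
\end{corol}

These results come from a minor arc estimate in which one of the two
variables has arbitrary coefficients. Write $e(x):=e^{2\pi ix}$, let
$n\sim N$ mean $N<n\le2N$, and for $|\beta_n|\le1$ put
\[
S_\beta(\theta):=\sum_{p\sim N}\sum_{n\sim N}(\log p)\,\beta_n\,e(pn\theta).
\]
Let $\Maj(R)\subset\R/\Z$ be the union of the arcs
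$|\theta-a/q|\le R/N^2$ with $q\le R$ and $(a,q)=1$.

\begin{theorem}\label{t2}
There is an absolute constant $0<c<\frac12$ such that the following holds.
Fix $D\ge1/c$ and let $R:=(\log N)^D$. Then every arc $I$ of length at most
$R^{-1/c}$ satisfies
\[
\int_{I\setminus\Maj(R)}|S_\beta(\theta)|^2\,d\theta\ll_D N^2R^{-c}.
\]
\end{theorem}

\section{Outline of the proof of Theorem~\ref{t2}}

Put $\LL:=\log N$. We approximate the centre of $I$ by a fraction $a/q$ and
distinguish two cases.

If $q$ is large, we expand the square and obtain a quadratic form on $\Z^2$
with kernel $e(\theta\det(u,u'))$, restricted to small determinants. It
splits into blocks indexed by Farey arcs, and in each block a change of
basis turns the kernel into a Fourier matrix. This gives the following
bound, proved in Section~\ref{slarge}.

\begin{prop}\label{p1}
Let $H\le N$ be a positive integer, and suppose that
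$|\theta-a/q|\le q^{-2}$ with $(a,q)=1$ and $q\le H^{1/4}$. Then
\[
\int_{|\eta|\le1/(2H)}|S_\beta(\theta+\eta)|^2\,d\eta\ll N^2\LL^3q^{-1/4}.
\]
\end{prop}

If $q$ is small, we pass to Dirichlet polynomials. We then need to improve
on the mean value theorem for the fourth moment of a polynomial of length
$N$, in a range only slightly shorter than $N^2$.

\begin{prop}\label{p2}
Let $Y$ be an integer with $\LL^2\le Y\le N^{10^{-6}}$, and let
\[
L:=Y^{2100},\qquad T:=N^2L^{-12},\qquad 1\le T_0\le T/2 .
\]
Let $U(t):=N^{-1}\sum_m\alpha_mm^{it}$, where $|\alpha_m|\le1$ and
$\alpha_m$ is supported on primes $m\sim N$. If $|U(t)|\le Y^{-7}$ for
$T_0\le|t|\le2T$, then
\[
\int_{2T_0\le|t|\le T}|U(t)|^4\,dt\ll\LL\,Y^{-1/56}.
\]
\end{prop}

The proof of Proposition~\ref{p2} has three steps.
\begin{itemize}
\item In Section~\ref{samp} we write the moment as a bilinear form with a
kernel $G(m/n)$. We amplify it with the primes $\ell\sim L$ and pass to the
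complementary divisor $d$ in the congruence
$\ell_1m_1\equiv\ell_2m_2\pmod n$. This device is due to Duke, Friedlander
and Iwaniec~\cite{DFI97}.
\item In Section~\ref{scs} we remove the coefficients by the Cauchy--Schwarz
inequality. Like Bettin and Chandee~\cite{BC}, we leave the sum over $d$
inside the square. The sum over $(m_1,m_2)$ can then be replaced by an
integral.
\item In Section~\ref{sint} we bound this integral. The primes $\ell_1$ and
$\ell_2$ now act by dilations, and so they play the role of the missing
small factor. The frequencies at which they give no cancellation are sparse
and are handled with the help of large value estimates, as in~\cite{MR}.
\end{itemize}

Theorem~\ref{t2} is deduced in Section~\ref{scompl}, and the other results
in Section~\ref{sapp}. The appendix contains a lattice point lemma and the
standard facts on Dirichlet polynomials that we use.

\begin{rem*}
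Throughout, $N$ is large. For a function $f$ on $(0,\infty)$ we write
$\widetilde f(t):=\int f(y)y^{-it}\frac{dy}y$ and
$\|f\|^2:=\int|f(y)|^2\frac{dy}y=\frac1{2\pi}\int|\widetilde f(t)|^2dt$.
We recall that consecutive Farey fractions $a/b<a'/b'$ of order $M$ are at
distance $1/(bb')$, that $\max(b,b')\ge M/2$, and that $(a,b),(a',b')$ is a
basis of $\Z^2$.
\end{rem*}

\section{The large denominators}\label{slarge}

In this section we prove Proposition~\ref{p1}. The Fej\'er kernel
$\mathcal F(\eta):=\sum_{|h|<H}(1-|h|/H)e(h\eta)$ is non-negative, and it is
$\gg H$ for $|\eta|\le1/(2H)$. We insert it and expand the square. Writing
$pn-p'n'=\det(u,u')$ with $u=(p,n')$ and $u'=(p',n)$, we find that the
integral is
\begin{equation}\label{quad}
\ll\frac1H\sum_{u,u'}f(u)\overline{f(u')}\,\nu(\det(u,u')),\qquad
\nu(h):=\int_{-1/2}^{1/2}\mathcal F(\eta)e(h(\theta+\eta))\,d\eta,
\end{equation}
where $f(p,n):=(\log p)\overline{\beta_n}$. Notice that $|\nu|\le1$ and that
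$\nu(h)=0$ for $|h|\ge H$.

A non-primitive $u$ has the form $(p,p)$. Then $p$ divides the determinant,
which must vanish, and so $u'=(p',p')$. These terms contribute
$O(N^2\LL^2/H)$, and we may assume that $u$ and $u'$ are primitive. The
slope of such a vector, that is the ratio of its first coordinate to its
second, lies in $(\frac12,2)$, and distinct slopes are at least $1/(4N^2)$
apart. Given $u$ and $h$, there is at most one $u'\in(N,2N]^2$ with
$\det(u,u')=h$. Hence each $u$ has at most $2H$ partners $u'$, and their
slopes are within $H/N^2$ of its own.

Let $\lambda:=q^{1/4}$ and take the Farey fractions of order
$M:=N(H\lambda)^{-1/2}$. Call $u$ \emph{bad} if its slope is within $H/N^2$
of one of them, or if it lies between two consecutive ones with
$\min(b,b')\le M/\lambda$. The bad slopes are covered by $O(M^2)$ intervals
of total length
\[
\ll\frac{M^2H}{N^2}+\sum_{b\le M/\lambda}\frac b{bM}\ll\frac1\lambda .
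\]
So there are $O(N^2/\lambda)$ bad vectors, and the pairs containing one
contribute $O(N^2\LL^2/\lambda)$ to~\eqref{quad}.

In every remaining pair the two slopes lie between the same consecutive
fractions. In the basis given by these fractions, $u$ and $u'$ have
coordinates $(x_1,x_2)$ and $(x_1',x_2')$ in $[1,J]$, where
$J:=2N\lambda/M=2(H\lambda^3)^{1/2}$, and
$\det(u,u')=\pm(x_1x_2'-x_2x_1')$. Up to a permutation of columns, the
matrix $(e(\vartheta(x_1x_2'-x_2x_1')))$ is the tensor product of
$(e(\vartheta xx'))_{x,x'\le J}$ and its conjugate. By Vinogradov's bilinear
estimate~\cite[Ch.~13]{IK}, its operator norm is
\[
\ll(J/q+1)(J+q\log2q)\ll J^2\LL/q
\qquad\text{if }|\vartheta-a/q|\le2q^{-2}.
\]
This applies to $\vartheta=\theta+\eta$ when $|\eta|\le H^{-1/2}$. The other
$\eta$ have $\mathcal F$-mass $O(H^{-1/2})=O(1/q)$, and for them we bound
the norm by $J^2$. Summing over the blocks, the remaining pairs contribute
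\[
\ll\frac{J^2\LL}{qH}\sum_u|f(u)|^2\ll N^2\LL^3\frac{\lambda^3}q .
\]
Proposition~\ref{p1} follows.

\section{The amplified fourth moment}\label{sfour}

We begin the proof of Proposition~\ref{p2}. Fix a smooth even function
$\phi$, non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and
supported in $[-2,2]$. Put $\psi(t):=\phi(t/T)-\phi(t/T_0)\ge0$ and
\[
\Xi(t):=\frac1{N^2}\sum_{m\ne n}\alpha_m\overline{\alpha_n}
\Big(\frac mn\Big)^{it}=|U(t)|^2+O\Big(\frac1N\Big),\qquad
G(y):=\frac1{2\pi}\int\psi(t)\Xi(t)y^{it}\,dt .
\]
The function $\Xi$ is real, and the integral in Proposition~\ref{p2} is
$\ll\mathcal I+T/N^2$, where
\begin{equation}\label{defI}
\mathcal I:=\frac1{2\pi}\int\psi(t)\Xi(t)^2\,dt
=\frac1{N^2}\sum_{m\ne n}\alpha_m\overline{\alpha_n}\,G(m/n).
\end{equation}
We have
$G(y)=N^{-2}\sum_{m\ne n}\alpha_m\overline{\alpha_n}K(\log(ym/n))$, where
$K(v)=TK_0(Tv)-T_0K_0(T_0v)$ for a fixed Schwartz function $K_0$. For
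distinct primes $m,n\sim N$ the numbers $\log(m/n)$ are
$\gg N^{-2}$ apart. Since $T\le N^2$, it follows that
\begin{equation}\label{Gb}
G(y)\ll1,\qquad yG'(y)\ll T,\qquad
\|G\|^2\ll\int|G(y)|\frac{dy}y\ll1 .
\end{equation}

\subsection{The amplifier and the complementary divisor}\label{samp}

Let $\Pp$ be the set of primes $\ell\sim L$, and let
$P:=|\Pp|\gg L/\LL$. We write $\E$ for an average over $\Pp$. Fix a smooth
function $0\le w\le1$, equal to $1$ on $[1,2]$ and supported in
$[\frac12,3]$. For a prime $n\sim N$,
\[
\sum_{m\ne n}\alpha_mG(m/n)=\sum_{x\in(\Z/n\Z)^*}\frac1P\sum_{\ell\in\Pp}\
\sum_{\ell m\equiv x\ (n)}\alpha_mG(m/n).
\]
We insert this in~\eqref{defI}, apply the Cauchy--Schwarz inequality in
$(n,x)$, and enlarge both ranges by positivity. This gives
$\mathcal I^2\ll\mathcal D/(NP)^2$, where
\[
\mathcal D:=\sum_{\ell_1,\ell_2\in\Pp}\sum_{m_1,m_2}
\alpha_{m_1}\overline{\alpha_{m_2}}
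\sum_{n\mid\ell_1m_1-\ell_2m_2}w\Big(\frac nN\Big)
G\Big(\frac{m_1}n\Big)\overline{G\Big(\frac{m_2}n\Big)} .
\]

Consider the diagonal terms $\ell_1=\ell_2=\ell$. There are $O(N)$ pairs
$(m_1,m_2)$ for each $n$ prime to $\ell$, and $O(\ell N)$ pairs for each $n$
divisible by $\ell$. So these terms contribute $O(PN^2)$.

For the other terms we write $u=(m_1,m_2)$, $\bl=(\ell_1,\ell_2)$ and
$k:=\ell_1m_1-\ell_2m_2$. Here $k\ne0$, because $m_1,m_2$ are primes larger
than $2L$. Exchanging the indices shows that the terms with $k<0$ are the
conjugates of those with $k>0$. For $k>0$ we put $k=dn$, and we obtain
\begin{equation}\label{IO}
\mathcal I^2\ll\frac1P+\frac{|\mathcal O|}{N^2P^2},\qquad
\mathcal O:=\sum_u\alpha_{m_1}\overline{\alpha_{m_2}}
\sum_{\ell_1\ne\ell_2}\ \sum_{d\ge1,\ d\mid k}\Phi_{\bl,d}(u),
\end{equation}
where
\[
\Phi_{\bl,d}(u):=w\Big(\frac k{dN}\Big)
G\Big(\frac{dm_1}k\Big)\overline{G\Big(\frac{dm_2}k\Big)} .
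\]
We use this definition for all $u\in(0,\infty)^2$, with $\Phi_{\bl,d}(u)=0$
when $k\le0$.

\subsection{Removing the coefficients}\label{scs}

Let $W(u):=w(m_1/N)w(m_2/N)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs2}
|\mathcal O|^2\ll N^2\sum_{\bl,d}\sum_{\bl',d'}\ \sum_{u\in\Gamma}
W(u)\Phi_{\bl,d}(u)\overline{\Phi_{\bl',d'}(u)},
\end{equation}
where $\Gamma$ is the lattice of all $u\in\Z^2$ with $d\mid k$ and
$d'\mid k':=\ell_1'm_1-\ell_2'm_2$. Only $d,d'\le12L$ occur.

Both linear forms $k$ and $k'$ are primitive. So in suitable integral
coordinates $(x,y)$ we have $k=x$ and $k'=ax+\Delta y$, where
$\Delta:=\ell_1\ell_2'-\ell_2\ell_1'$ and $(a,\Delta)=1$. Hence
\[
[\Z^2:\Gamma]=\frac{dd'}{(d,d',\Delta)},\qquad dd'\Z^2\subset\Gamma .
\]
For $z\in\R^2$, the derivatives of $\log(m_1/k)$ and $\log(m_2/k)$ in the
direction $z$ are $\ell_2\det(u,z)/(m_1k)$ and $\ell_1\det(u,z)/(m_2k)$.
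Also $k\ge N/2$ on the support of $\Phi_{\bl,d}$. Thus, by~\eqref{Gb},
\begin{equation}\label{der}
\partial_z\Phi_{\bl,d}(u)\ll
L\Big(\frac{|z|}N+\frac{T|\det(u,z)|}{N^2}\Big)
\end{equation}
on the support of $W$. By Lemma~\ref{llat}, the sum over $\Gamma$
in~\eqref{cs2} equals the corresponding integral divided by the index, with
an error $O(L^3N\sqrt T\LL)=O(N^2\LL L^{-3})$. There are $O(P^4L^2)$ choices
of $(\bl,d,\bl',d')$. Writing
$(d,d',\Delta)=\sum_{j\mid d,\,j\mid d',\,j\mid\Delta}\varphi(j)$, we deduce
from~\eqref{IO} that
\begin{equation}\label{IM}
\mathcal I^4\ll\frac\LL L+\sum_{j\le12L}|\mathcal M_j|,
\end{equation}
where
\[
\mathcal M_j:=\frac{\varphi(j)}{P^4N^2}
\sum_{\substack{\bl,\bl'\\ j\mid\Delta}}
\int W\,\Psi_{\bl,j}\overline{\Psi_{\bl',j}}\,du,\qquad
\Psi_{\bl,j}:=\sum_{j\mid d}\frac{\Phi_{\bl,d}}d .
\]

\subsection{The common factors}

For given $u$ and $\bl$ the variable $d$ is confined to an interval of the
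form $[y,6y]$, so $\Psi_{\bl,j}\ll1/j$. For given $\bl$ the condition
$j\mid\Delta$ puts $\bl'$ in $j$ classes modulo $j$, which contain
$O(L^2/j)$ vectors altogether. Therefore
\begin{equation}\label{bigj}
\mathcal M_j\ll\LL^2j^{-2}.
\end{equation}

For small $j$ we split $\bl$ and $\bl'$ into classes modulo $j$. For a class
$\mathbf c\in(\Z/j\Z)^2$ let
\[
\Psi:=\frac1{P^2}\sum_{\substack{\bl\in\Pp^2\\ \bl\equiv\mathbf c\ (j)}}
\Psi_{\bl,j}\ll1 .
\]
We have restored the terms $\ell_1=\ell_2$, which changes $\Psi$ by
$O(1/P)$. In the next section we prove that, uniformly in $j$ and
$\mathbf c$,
\begin{equation}\label{goal}
\frac1{N^2}\int W|\Psi|^2\,du\ll Y^{-1/2}.
\end{equation}
As there are at most $j^4$ pairs of classes, this gives
$\mathcal M_j\ll j^5Y^{-1/2}$. We use this bound for $j\le Y^{1/14}$ and
\eqref{bigj} for larger $j$. Then~\eqref{IM} becomes
$\mathcal I^4\ll\LL^2Y^{-1/14}$, and Proposition~\ref{p2} follows.

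\section{Bounding the integral}\label{sint}

In this section we prove~\eqref{goal}.

\subsection{Separating the primes}

Put $m_2=\gamma N$ and $m_1=ym_2$, so that $du=N^2\gamma\,d\gamma\,dy$. Fix
$\gamma\in[\frac12,3]$ and regard $\Psi$ as a function of $y$. The function
$E(y):=w(\gamma y)\overline{\Psi(y)}$ is supported in $[\frac16,6]$, and
by~\eqref{der} it satisfies $E\ll1$ and $E'\ll LT\le N^2$. It is enough to
show that $\mathcal T:=\int E\Psi\,dy$ is $O(Y^{-1/2})$.

Consider the term of $\mathcal T$ indexed by $\bl$ and $d$. The arguments
$y_i:=dm_i/k$ of $G$ satisfy $\ell_1y_1-\ell_2y_2=d$ and $y_1/y_2=y$. Write
$\delta:=d/L$ and take $x:=\ell_1y_1/L$ as the variable of integration. Then
\[
y_1=\frac{Lx}{\ell_1},\qquad y_2=\frac{L(x-\delta)}{\ell_2},\qquad
y=\frac{\ell_2}{\ell_1}\,\frac x{x-\delta},\qquad
\frac{|dy|}d=\frac1L\,\frac{\ell_2}{\ell_1}\,\frac{|dx|}{(x-\delta)^2}.
\]
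The factor $w(k/(dN))\overline{G(y_2)}=w(\gamma/y_2)\overline{G(y_2)}$ no
longer depends on $\ell_1$, and it vanishes unless
$\frac16\le x-\delta\le12$. Fix a smooth $\omega\ge0$, equal to $1$ on
$[\frac16,12]$ and supported in $[\frac17,13]$. The Cauchy--Schwarz
inequality in $(d,\ell_2,x)$ gives
\[
|\mathcal T|^2\ll\frac1L\sum_{d\le12L}\E_{\ell_2}\int\omega(x-\delta)
\bigg|\E_{\ell_1}a(\ell_1)\,
E\Big(\frac{\ell_2}{\ell_1}\frac x{x-\delta}\Big)
G\Big(\frac{Lx}{\ell_1}\Big)\bigg|^2dx
\]
for certain coefficients $|a(\ell_1)|\le1$. Expanding the square,
\begin{equation}\label{TT}
|\mathcal T|^2\ll\E_{\ell,\ell'}\Big|\int F(x)\,\A g(x)\,dx\Big|,
\end{equation}
where
\begin{gather*}
F(x):=G(Lx/\ell)\overline{G(Lx/\ell')},\qquad
f(y):=E(y/\ell)\overline{E(y/\ell')},\qquad
g(y):=\E_{\ell_2}f(\ell_2y),\\
\A g(x):=\frac1L\sum_{d\le12L}\omega(x-\delta)\,
g\Big(\frac x{x-\delta}\Big).
\end{gather*}
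We have $\|F\|\ll1$, $\|f\|\ll1$ and $\|yf'\|\ll N^2$.

The function $\A g$ is supported in $[\frac17,25]$. On the support of
$\omega(x-\delta)$, the derivative of $\log(x/(x-\delta))$ has size
$\asymp\delta$. So the summand indexed by $d$ has norm
$O(\delta^{-1/2}\|g\|)$, and
\begin{equation}\label{Ab}
\|\A g\|\ll\|g\|\qquad\text{for every function }g .
\end{equation}

Now $\widetilde g(s)=\widetilde f(s)Z(s)$, where $Z(s):=\E_\ell\ell^{is}$.
Let
\[
\mathcal E:=\{s:\ Y^{10}<|s|\le N^3,\ |Z(s)|>1/Y\}.
\]
We write $g=g_0+g_1+g_2$ by restricting $\widetilde g$ to $|s|\le Y^{10}$,
to $\mathcal E$, and to the remaining $s$, respectively. Then
$\|g_2\|\ll1/Y+N^2/N^3\ll1/Y$. By~\eqref{Ab}, the contribution of $g_2$
to~\eqref{TT} is $O(1/Y)$.

\subsection{The high frequencies}

We expand $\int|\A g_1|^2dx$ as a sum over $d$ and $d'$. The terms $d=d'$
contribute $\ll L^{-2}\sum_d\delta^{-1}\ll\LL/L$. In the other terms we
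apply Mellin inversion to $g_1$, which leads to the integrals
\begin{equation}\label{osc}
\int\omega(x-\delta)\omega(x-\delta')
\Big(\frac x{x-\delta}\Big)^{is}\Big(\frac x{x-\delta'}\Big)^{-is'}dx .
\end{equation}
The derivative of the phase is
\[
\frac{\lambda(x)}{x(x-\delta)(x-\delta')},\qquad
\lambda(x):=s'\delta'(x-\delta)-s\delta(x-\delta').
\]
Evaluating the linear function $\lambda$ at $\delta$ and $\delta'$, we see
that the maximum of $|\lambda|$ on $[0,25]$ is at least
$V:=|ss'\delta\delta'|^{1/2}|\delta-\delta'|$. Hence
$|\lambda|\ge V^{1/2}$ on $[0,25]$, except on an interval of length
$O(V^{-1/2})$. We bound the contribution of that interval trivially. On each
side of it $1/\lambda$ is monotonic, and we integrate by parts. This shows
that~\eqref{osc} is $O(V^{-1/2})$. Since
\[
\frac1{L^2}\sum_{\substack{d,d'\le12L\\ d\ne d'}}
(\delta\delta')^{-1/4}|\delta-\delta'|^{-1/2}\ll1,
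\]
we obtain
\[
\|\A g_1\|^2\ll\frac\LL L+
\Big(\int_{\mathcal E}|\widetilde g(s)|\,|s|^{-1/4}ds\Big)^2
\ll\frac\LL L+\int_{\mathcal E}|s|^{-1/2}ds .
\]
By Lemma~\ref{ldir}(ii), the set $\mathcal E\cap[-S,S]$ has measure $O(Y^3)$
for $S=L$ and measure $O(S^{1/50})$ for $S\ge L$. So the last integral is
$\ll Y^3Y^{-5}+L^{-1/4}$. It follows that $g_1$ contributes $O(1/Y)$
to~\eqref{TT}.

\subsection{The low frequencies}

We have $\|g_0\|\ll1$ and $\|yg_0'\|\ll Y^{10}$. Differentiating $\A g_0$
term by term and arguing as for~\eqref{Ab}, we see that
$v(x):=x\,\A g_0(x)$ satisfies $\|v\|\ll1$ and $\|xv'\|\ll Y^{10}$. By
Parseval's formula,
\begin{equation}\label{low}
\int F\,\A g_0\,dx=\frac1{2\pi}\int\widetilde F(s)\widetilde v(-s)\,ds
\ll\Big(\int_{|s|\le Y^{11}}|\widetilde F(s)|^2ds\Big)^{1/2}+\frac1Y .
\end{equation}
Moreover,
\[
|\widetilde F(s)|=\frac1{2\pi}\Big|\int\widetilde G(t+s)
\overline{\widetilde G(t)}\,(\ell'/\ell)^{it}\,dt\Big|.
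\]
Put $b(t):=|\widetilde G(t+s)\widetilde G(t)|$. Then $b$ is supported in
$[-2T,2T]$, its integral is $O(1)$, and
\[
\E_{\ell,\ell'}|\widetilde F(s)|^2\le\iint b(t)b(t')|Z(t-t')|^2\,dt\,dt'.
\]

The region $|Z(t-t')|\le Y^{-7}$ contributes $O(Y^{-14})$. For fixed $t'$,
the remaining $t$ form a set of measure at most $N^{1/10}$, by
Lemma~\ref{ldir}(ii). Recall that $\widetilde G=\psi\,\Xi$ is supported
where $T_0\le|t|\le2T$, and that $|U|\le Y^{-7}$ there. By
Lemma~\ref{ldir}(iii), every set $\mathcal U$ of measure at most $N^{1/10}$
therefore satisfies
\[
\int_{\mathcal U}|\widetilde G|^2dt\ll
Y^{-14}\int_{\mathcal U\cap[-2T,2T]}|U|^2dt+\frac1N\ll\LL Y^{-14}.
\]
Since $b(t)\le|\widetilde G(t)|^2+|\widetilde G(t+s)|^2$, we conclude that
$\E_{\ell,\ell'}|\widetilde F(s)|^2\ll\LL Y^{-14}$ for every $s$. So the
average of~\eqref{low} is $\ll(\LL Y^{-3})^{1/2}+1/Y\ll1/Y$.

Altogether $|\mathcal T|^2\ll1/Y$. This proves~\eqref{goal}, and with it
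Proposition~\ref{p2}.

\section{Conclusion of the proof of Theorem~\ref{t2}}\label{scompl}

Let $Y:=\lfloor R^{1/17}\rfloor$, define $L$ and $T$ as in
Proposition~\ref{p2}, and put
\[
T_0:=Y^8,\qquad Q:=Y^{1/448},\qquad H:=(YL^{12})^4 .
\]
If $c$ is small enough, then $Q\ge\LL^{100}$, $Q^{1/5}\ge R^c$ and
$H\le R^{1/c}$. Let $\theta$ be the centre of $I$. By Dirichlet's theorem
there is a reduced fraction $a/q$ with $q\le H^{1/4}$ and
$|\theta-a/q|\le1/(qH^{1/4})$. If $q>Q$, the theorem follows from
Proposition~\ref{p1}.

Suppose that $q\le Q$, and write $X:=N^2$. Every point of
$I\setminus\Maj(R)$ has the form $a/q+\xi/X$ with $R\le|\xi|\le2T/Y$. We
expand $e(apn/q)$, as a function of $p$, in the characters modulo $q$. Then
$S_\beta(a/q+\xi/X)/\log2N$ becomes a sum of at most $Q$ expressions
\[
\Sigma(\xi):=\sum_{p\sim N}\sum_{n\sim N}\alpha_p\beta'_n\,e(\xi pn/X),
\qquad\alpha_p=\frac{\chi(p)\log p}{\log2N},\quad|\beta'_n|\le1 .
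\]
Fix one of them, and put $U(t):=N^{-1}\sum\alpha_pp^{it}$ and
$U_1(t):=N^{-1}\sum\beta'_nn^{it}$. By duality,
\begin{equation}\label{dual}
\frac1X\Big(\int_{R\le|\xi|\le2T/Y}|\Sigma(\xi)|^2d\xi\Big)^{1/2}
=\frac1X\sum_{p,n}\alpha_p\beta'_n\,g(pn/X)
\end{equation}
for some $g$ of norm $1$ in $L^2(\R)$ whose Fourier transform is supported
in $R\le|\xi|\le2T/Y$. Let $v$ be the product of $g$ with a fixed smooth
function equal to $1$ on $[1,4]$ and supported in $[\frac12,5]$. Then
\eqref{dual} equals
\[
\frac1{2\pi}\int\widetilde v(t)X^{-it}U(t)U_1(t)\,dt .
\]
We have $\|v\|\ll1$ and $\|xv'\|\ll T/Y$. Also $g$ has an antiderivative of
norm $O(1/R)$ in $L^2(\R)$, so integration by parts gives
$\widetilde v(t)\ll(1+|t|)/R$.

The range $|t|\le2T_0$ thus contributes $\ll T_0^2/R\le1/Y$. By
Lemma~\ref{ldir}(i), the range $|t|>T$ contributes
\[
\ll\frac TY\Big(\int_{|t|>T}|UU_1|^2\frac{dt}{t^2}\Big)^{1/2}
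\ll\frac{\LL^{3/2}}Y .
\]
The hypothesis of Proposition~\ref{p2} holds by Lemma~\ref{ldir}(iv). Hence
the remaining range contributes
\[
\ll\Big(\int_{2T_0\le|t|\le T}|U|^4dt\Big)^{1/4}
\Big(\int_{-T}^T|U_1|^4dt\Big)^{1/4}\ll\LL Y^{-1/224}=\LL Q^{-2}.
\]
So~\eqref{dual} is $O(\LL^2Q^{-2})$. Summing over the characters,
\[
\int_{I\setminus\Maj(R)}|S_\beta|^2d\theta
\ll X(Q\LL)^2(\LL^2Q^{-2})^2\ll N^2Q^{-1},
\]
and the proof is complete.

\section{Proofs of Theorem~\ref{t1} and of the corollaries}\label{sapp}

Let $R=\LL^D$ with $D$ large in terms of $A$, and take $B:=D/c$. Put
\[
S(\theta):=\sum_{p,p'\sim N}\log p\log p'\,e(pp'\theta),
\qquad\text{so that}\qquad
r(h)=\int_0^1|S(\theta)|^2e(-h\theta)\,d\theta .
\]
We may assume that $0<|h|\le6N^2$, since $r(h)$ and $\mathfrak I(h/N^2)$
vanish for larger $h$. Write $\Maj=\Maj(R)$, and let $\mathfrak m$ be its
complement.

\subsection{The minor arcs}

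Let $C(\theta)=\sum_{h\in\mathcal H}z_he(-h\theta)$ with $\sum|z_h|^2=1$,
and divide the circle into $H$ equal arcs $I$. The large sieve
inequality~\cite[Ch.~7]{IK} gives $\sum_I\sup_I|C|^2\ll H$. Applying
Theorem~\ref{t2} to $S/\log2N$, we get
$\int_{\mathfrak m}|SC|^2\ll HN^2\LL^2R^{-c}$. Also
$\int_0^1|S|^2\ll N^2\LL^2$. By the Cauchy--Schwarz inequality and duality,
\begin{equation}\label{minor}
\sum_{h\in\mathcal H}\Big|\int_{\mathfrak m}|S(\theta)|^2e(-h\theta)\,
d\theta\Big|^2\ll HN^4\LL^4R^{-c}.
\end{equation}
This reduction to short arcs is standard; compare~\cite{MRT}.

\subsection{The major arcs}

For $q\le R$, $(a,q)=1$ and $|\xi|\le R$, the Siegel--Walfisz theorem and
partial summation give
\[
S\Big(\frac aq+\frac\xi{N^2}\Big)
=\frac{\mu(q)}{\varphi(q)}N^2J(\xi)+O(N^2R^{-5}),
\]
where
\[
J(\xi):=\int_1^2\!\!\int_1^2e(\xi xy)\,dx\,dy
=\int\rho(u)e(\xi u)\,du\ll(1+|\xi|)^{-2}.
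\]
Integrating over $\Maj$, and then extending the integral over $\xi$ to $\R$,
\begin{equation}\label{major}
\int_{\Maj}|S(\theta)|^2e(-h\theta)\,d\theta
=N^2\,\mathfrak I\Big(\frac h{N^2}\Big)
\sum_{q\le R}\frac{\mu^2(q)c_q(h)}{\varphi(q)^2}
+O\Big(\frac{N^2\LL}R\Big).
\end{equation}
For square-free $q$ we have $|c_q(h)|=\varphi((q,h))$. So the terms $q>R$ of
$\mathfrak S(h)$ have sum
\[
\ll\sum_{d\mid h}\frac{\mu^2(d)}{\varphi(d)}\min\Big(1,\frac dR\Big).
\]
The part with $d\le H$ has mean $O(\LL/R)$ over $\mathcal H$. A divisor
$d>H$ has either a prime factor larger than $\sqrt H$ or a divisor in
$(\sqrt H,H]$. Hence the part with $d>H$ is
\[
\ll\frac{|h|}{\varphi(|h|)}\bigg(\frac\LL{\sqrt H}
+\sum_{\substack{d\mid h\\ \sqrt H<d\le H}}\frac1{\varphi(d)}\bigg),
\]
which has mean $O(\LL^2/\sqrt H)=O(\LL^2/R)$. Theorem~\ref{t1} now follows
from~\eqref{minor}, \eqref{major} and Markov's inequality.

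\subsection{The corollaries}

For Corollary~\ref{c1}, apply Theorem~\ref{t1} with $A=1$ and
$N=\exp(H^{1/B})$, and notice that $\mathfrak I$ is continuous with
$\mathfrak I(0)>0$.

For Corollary~\ref{c2}, take $N=\sqrt{x/3}$. We repeat the argument above
with $|S|^2$ replaced first by $S^2$ and then by $SS_1$, where
$S_1(\theta):=\sum_{p\le6N^2}(\log p)e(p\theta)$. The bound~\eqref{minor}
remains valid, since $\int_0^1|S_1|^2\ll N^2\LL$. On the major arcs $S_1$
has the same approximation as $S$, with $\rho$ replaced by the indicator
function of $[0,6]$. So the singular series is unchanged, while
$\mathfrak I(v)$ becomes $(\rho*\rho)(v)$ in the first case and
$\int_1^v\rho(u)\,du$ in the second. Both are $\gg1$ for $3\le v\le6$, and
this range contains $h/N^2$ for all $h\in[x,2x]$.

\appendix

\section{Appendix: lattice points and Dirichlet polynomials}

\begin{lemma}\label{llat}
Let $T\ge1$, and let $f\in C^1(\R^2)$ be supported in $[N/2,3N]^2$ and
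satisfy
\[
|\partial_zf(u)|\le\frac{|z|}N+\frac{T|\det(u,z)|}{N^2}
\qquad(u,z\in\R^2).
\]
Let $\Gamma$ be a lattice with $\kappa\Z^2\subset\Gamma\subset\Z^2$, where
$\kappa$ is a positive integer and $\kappa\sqrt T\le N$. Then
\[
\sum_{u\in\Gamma}f(u)=\frac1{[\Z^2:\Gamma]}\int_{\R^2}f(u)\,du
+O(\kappa N\sqrt T\,\LL).
\]
\end{lemma}

\begin{proof}
Take the Farey fractions of order $M:=\sqrt T$ in $[0,7]$. For consecutive
fractions $a/b<a'/b'$ put $z=(a,b)$ and $z'=(a',b')$. The cones
$\{xz+x'z':x>0,\ x'\ge0\}$ are disjoint and cover the support of $f$. We
tile each cone by half-open parallelograms with sides $\kappa z$ and
$\kappa z'$. A tile has area $\kappa^2$ and contains exactly
$\kappa^2/[\Z^2:\Gamma]$ points of $\Gamma$. So the error on a tile is at
most its area times the oscillation of $f$ on it.

The tiles have diameter $O(\kappa M)=O(N)$. On those that meet the support
of $f$ we thus have $x\ll N/b$ and $x'\ll N/b'$, and in one cone their total
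area is $O(N^2/(bb'))$. Since $|\det(u,z)|=x'$ and $|\det(u,z')|=x$, the
oscillation on such a tile is
\[
\ll\frac\kappa N\Big(M+\frac T{\min(b,b')}\Big).
\]
The lemma follows, because $\sum1/(bb')=7$ and
\[
\sum\frac1{bb'\min(b,b')}\ll\sum_{b\le M}\frac b{b^2M}\ll\frac\LL M .
\qedhere
\]
\end{proof}

\begin{lemma}\label{ldir}
Let $U$ and $U_1$ be polynomials of the form
$N^{-1}\sum_{n\sim N}a_nn^{it}$ with $|a_n|\le1$, and let $Z(t)$ be the
average of $\ell^{it}$ over the primes $\ell\sim L$.
\begin{enumerate}
\item[\rm(i)] For $S>0$ we have
$\int_{-S}^S|UU_1|^2dt\ll(1+S/N^2)\LL^3$.
\item[\rm(ii)] Let $\LL^2\le V\le L^{1/300}$ and $L\le S\le N^4$, and put
$k:=\lceil\log S/\log L\rceil$. The set of $|t|\le S$ with $|Z(t)|>1/V$ has
measure $\ll V^{3k}\le S^{1/50}$.
\item[\rm(iii)] If $\mathcal U\subset[-N^2,N^2]$ has measure at most
$N^{1/10}$, then $\int_{\mathcal U}|U|^2dt\ll\LL$.
\item[\rm(iv)] If $A>0$ is fixed, $\chi$ is a character of modulus at most
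$\LL^A$, and $|t|\le N^2$, then
$\sum_{p\sim N}\chi(p)p^{it}\log p\ll_AN/(1+|t|)+N\LL^{-A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean value theorem~\cite[Theorem~9.1]{IK} states that
\[
\int_{-S}^S\Big|\sum_{n\le M}b_nn^{it}\Big|^2dt\ll(S+M)\sum_{n\le M}|b_n|^2 .
\]
This gives (i), since the coefficients of $N^2UU_1$ are bounded by the
divisor function. Applied to $Z^k$, it gives
\[
\int_{-S}^S|Z|^{2k}dt\ll(2L)^kk!\,P^{-k}\le(2Lk/P)^k,
\]
where $P$ is the number of primes $\ell\sim L$. As
$Lk/P\ll k\log L\ll\LL$, the last expression is at most $V^k$. Part (ii)
follows, because $k\le2\log S/\log L$.

For (iii) we use the Hal\'asz--Montgomery argument. By duality and Schur's
test,
\[
\int_{\mathcal U}|U|^2dt\ll\frac1N\sup_{t'\in\mathcal U}\int_{\mathcal U}
\Big|\sum_{n\sim N}n^{i(t-t')}\Big|\,dt .
\]
Van der Corput's estimates~\cite[Ch.~8]{IK} give
$\sum_{n\sim N}n^{it}\ll N/(1+|t|)+N^{1/2}|t|^{1/6}\LL$ for $|t|\le2N^2$.
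The right-hand side above is therefore $\ll\LL+N^{1/10-1/6}\LL$.

Part (iv) is the standard consequence of the Vinogradov--Korobov zero-free
region for Dirichlet $L$-functions and Siegel's theorem; see for
instance~\cite[Section~2]{MRT}.
\end{proof}

\end{document}
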